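\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Liou}{Liou}
\DeclareMathOperator{\AC}{AC}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\hocolim}{hocolim}
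\DeclareMathOperator{\rk}{rank}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\del}{\partial}
\newcommand{\hq}{/\!\!/}
\newcommand{\st}{\mathrm{st}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The homotopy type of stabilized Liouville automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the homotopy type of the automorphism group of an arbitrary Liouville manifold $M$ after stabilization by $\CC$. The group is an extension of the tangential simple homotopy equivalences of $M$ by the stable pseudo-isotopy space of $M$, so it is governed by Waldhausen's algebraic $K$-theory of spaces. For Euclidean space it is $U\times\Omega^2\Wh(*)$. The main step is an $h$-principle for families of Liouville structures, in which the number of stabilizations depends only on the dimension and on the number of parameters. We prove it by a symplectic version of Jouanolou's trick.
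\end{abstract}

\tableofcontents

\section{Introduction}

The natural symmetries of a Liouville manifold $M$ are the exact symplectomorphisms that are conical near infinity. They form a group $\Aut^o(M)$. Oh and Tanaka~\cite{OT} constructed a coherent action of this group on the wrapped Fukaya category $\cW(M)$, and proposed it as a means of studying the homotopy type of the group. Two questions stand behind their work.

The first is what this homotopy type is. Holomorphic curves settle some examples in dimension four. In dimension six and above we know of no Liouville manifold, not even $\CC^n$, for which there is an answer.

The second is what remains of the group when Floer theory has nothing to say. Multiplying by $\CC$ kills the wrapped Fukaya category, and with it the target of the action. One may ask whether some other rigidity survives in families, or whether only topology is left.

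We answer both questions after stabilization, for every $M$ and in all degrees.

\begin{notation}
We write
\[
\Aut^{\st}(M)=\hocolim_k \Aut^o(M\times\CC^k);
\]
the maps in this colimit are defined in Section~\ref{sec:classifying}. We let $\hAut(M,TM)$ be the space of homotopy equivalences $f:M\to M$ equipped with a stable isomorphism of complex vector bundles $TM\cong f^*TM$. We let $\hAut^s(M,TM)$ be the union of those components for which $f$ is simple. Finally, $\cP(M)$ is the stable pseudo-isotopy space of smooth topology. By the theorem of Waldhausen, Jahren and Rognes it is $\Omega^2\Wh(M)$, where $\Wh(M)$ is the smooth Whitehead space.
\end{notation}

\begin{theorem}\label{thm:main}
For every connected Liouville manifold $M$ there is a homotopy fiber sequence
\[
\cP(M)\longrightarrow \Aut^{\st}(M)\longrightarrow \hAut^s(M,TM),
\]
and the second map is surjective on components.
\end{theorem}

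We do not assume that $M$ is Weinstein. Theorem~\ref{thm:main} follows from an $h$-principle. For a compact connected manifold $W$ with non-empty boundary, let $\Liou(W)$ and $\AC(W)$ be the spaces of Liouville structures and of almost complex structures on $W$. Let $W^{(N)}$ be $W\times D^{2N}$ with its corners rounded. (Precise models are in Section~\ref{sec:structures}.)

\begin{theorem}\label{thm:h}
For all $n\geq1$ and $d\geq0$ there is an integer $N=N(n,d)$ with the following property. If $\dim W=2n$, then every commutative square
\[
\xymatrix{
\del D^d \ar[r]\ar[d] & \Liou(W)\ar[d]\\
D^d\ar[r] & \AC(W)
}
\]
becomes, after $N$ stabilizations, homotopic through such squares to one that admits a diagonal $D^d\to\Liou(W^{(N)})$. In particular, the map
\[
\hocolim_k\Liou(W^{(k)})\to\hocolim_k\AC(W^{(k)})
\]
is a weak homotopy equivalence.
\end{theorem}

Let $M$ be the completion of a Liouville domain $W$. Write $\Diff^U(W)$ for the group of diffeomorphisms of $W$ that are equipped with a homotopy between the almost complex structure and its pullback. The uniform bound in Theorem~\ref{thm:h} gives a statement in finite dimensions.

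\begin{cor}\label{cor:finite}
Let $\dim M=2n$ and $N\geq N(n,j+2)$. A class in $\pi_j\Aut^o(M)$ that is trivial in $\pi_j\Diff^U(W)$ is trivial in $\pi_j\Aut^o(M\times\CC^N)$. The stabilization of every class in $\pi_j\Diff^U(W)$ comes from $\pi_j\Aut^o(M\times\CC^N)$.
\end{cor}

So any symplectic phenomenon that is invisible to almost complex topology disappears after a bounded number of stabilizations. The simplest case of Theorem~\ref{thm:main} is already of interest.

\begin{cor}\label{cor:ball}
There is a weak equivalence $\Aut^{\st}(\CC^n)\simeq U\times\Omega^2\Wh(*)$. The group $\pi_j\Aut^{\st}(\CC^n)$ has rank $0$ for $j$ even, rank $1$ for $j\equiv1\bmod4$, and rank $2$ for $j\equiv3\bmod4$. The first groups are
\[
\begin{array}{c|cccccccc}
j&0&1&2&3&4&5&6&7\\ \hline
\pi_j&0&\ZZ\oplus\ZZ/2&0&\ZZ^2&0&\ZZ\oplus\ZZ/2&0&\ZZ^2\oplus\ZZ/2
\end{array}
\]
\end{cor}

The vanishing of $\pi_0$ is a stable symplectic form of Cerf's theorem. It holds more generally.

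\begin{cor}\label{cor:sc}
Let $M$ be simply connected. Then $\pi_0\Aut^{\st}(M)\cong\pi_0\hAut(M,TM)$. For each $j\geq1$, the group $\pi_j\Aut^{\st}(M)$ is finitely generated, and it is a direct summand of $\pi_j\Aut^o(M\times\CC^k)$ for all large $k$.
\end{cor}

The main examples of~\cite{OT} are cotangent bundles. There the action on $\cW(T^*Q)$ relates automorphisms to the homology of the free loop space $LQ$. The free loop space reappears here, although the Fukaya category is gone. For $Q$ simply connected one has
\begin{equation}\label{eq:rank}
\rk\pi_j\cP(Q)=\rk K_{j+2}(\ZZ)+\rk H^{S^1}_{j+1}(LQ,*)-\rk H_{j+2}(Q).
\end{equation}

\begin{cor}\label{cor:cotangent}
Let $Q$ be closed and connected. If $\pi_{j+1}\Diff(Q)\to\pi_{j+1}\hAut(Q)$ is onto, then $\pi_j\cP(Q)\to\pi_j\Aut^{\st}(T^*Q)$ is injective. The same holds rationally.
\end{cor}

\begin{example}
For $Q=S^1$ the hypothesis holds in every degree, and $\pi_0\cP(S^1)$ is an infinite sum of copies of $\ZZ/2$~\cite{HW}. Hence $\pi_0\Aut^{\st}(T^*S^1)$ contains such a sum. For $Q=S^m$ the hypothesis holds rationally, thanks to the action of $SO(m+1)$. So for $m\geq2$ all the classes counted by~\eqref{eq:rank} survive.
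\end{example}

\begin{remark}[Relation to earlier work]
Eliashberg and Gromov~\cite{EG} proved that tangentially homotopy equivalent Liouville manifolds become symplectomorphic after stabilization. Eliashberg, Ogawa and Yoshiyasu~\cite{EOY} proved that, under the necessary topological hypothesis, one stabilization is symplectomorphic to a flexible Weinstein manifold. These are the closest precursors of Theorem~\ref{thm:h}. Their symplectomorphisms come from an infinite process and have no control at infinity; in particular the contact boundary is left undetermined~\cite[Remark~1.2]{EOY}. Breen and Christian~\cite{BC} obtained such control for torus bundle domains.

The distinction matters. A symplectic manifold does not determine its boundary at infinity~\cite{Co}, although for Weinstein manifolds it does determine the wrapped Fukaya category~\cite{HS}. The infinite process forgets exactly the Whitehead torsion, whose higher form is the fiber in Theorem~\ref{thm:main}.

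For flexible Weinstein manifolds, Cieliebak and Eliashberg~\cite[Chapter~14]{CE} proved the $h$-principle on path components, and realized smooth pseudo-isotopy classes symplectically. Their handle-by-handle method needs Weinstein structures. A family of Liouville automorphisms gives a family of Liouville forms that is not known to be Weinstein, even when $M$ is. Algebraic $K$-theory of spaces has also entered symplectic topology through generating functions, as a constraint on Lagrangians~\cite{Kr,ACGK,CP}. We use neither handles nor generating functions in the proof of Theorem~\ref{thm:h}.
\end{remark}

\subsection{Future directions}

\subsubsection{Fixed dimension}
Our calculation is stable: we do not determine $\Aut^o(M)$ for any single $M$. Theorem~\ref{thm:h} is false without stabilization, as exotic Stein structures on Euclidean space show~\cite{SS}. We do not know whether the connectivity of $\Aut^o(\CC^n)\to\Aut^{\st}(\CC^n)$ tends to infinity with $n$. This would be a symplectic version of Igusa's stability theorem.

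\subsubsection{Stabilizing without killing the Fukaya category}
Lazarev, Sylvan and Tanaka~\cite{LST} stabilize Liouville sectors by $T^*[0,1]$, which preserves the wrapped category. We do not treat that stabilization, or sectors with boundary. One would like to describe the resulting automorphism groups by combining the action of~\cite{OT} with the topological data of Theorem~\ref{thm:main}.

\subsection{Outline of proofs}

Take a complex structure on $W\times\CC^N$ for which $W\times0$ is totally real. A thin neighborhood of $W\times0$ is then a Liouville domain, and it depends only on formal data. The idea of comparing $W\times\CC^N$ with such a neighborhood goes back to~\cite{EG}. The difficulty is to connect the two through domains whose boundary stays convex.

Jouanolou~\cite{Jo} observed that every projective variety is the base of an affine space bundle whose total space is affine. Such a bundle deforms to a negative vector bundle. Along this deformation the zero section passes from being totally real to being complex, while a large tube around it stays pseudoconvex.

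We imitate this over a Liouville domain $(W,\lambda)$. The negative bundle is the trivial bundle with connection $d+ik\lambda$. The affine structure is given by a $(0,1)$-form $\beta$. Plurisubharmonicity of the fiberwise norm comes down to one pointwise inequality for $\beta$ (Lemma~\ref{lem:levi}), which we arrange using the Gaussian sections of Donaldson~\cite{Do}. Once the norm is strictly plurisubharmonic, $\lambda$ can be scaled to zero and the tube can be shrunk. No transversality is needed, so the construction works with any number of parameters.

This proves Theorem~\ref{thm:h}, in Section~\ref{sec:affine}. Theorem~\ref{thm:main} is then a calculation in smooth topology, carried out in Section~\ref{sec:smooth}.

\subsection{Conventions}

Liouville manifolds are of finite type. We write $d^c\Phi=-d\Phi\circ J$. A $2$-form $\Omega$ \emph{tames} $J$ if $\Omega(V,JV)>0$ for all $V\neq0$; such a form is non-degenerate. The Hermitian product on $\CC^N$ is $\langle a,b\rangle=\sum\bar a_ib_i$, and the Liouville form on $\CC^N$ is
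\[
\sigma=d^c|y|^2=2\Im\langle y,dy\rangle .
\]
Its Liouville vector field is $\frac12y\del_y$. Spaces of tensors have the $C^\infty$ topology, and compact families are taken to be smooth. The symbol $\hq$ denotes a homotopy quotient.

\section{Geometric background}

\subsection{Spaces of structures}\label{sec:structures}

Let $W$ be a compact connected manifold with non-empty boundary. A \emph{Liouville form} on $W$ is a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the vector field $Z$ given by $\iota_Zd\lambda=\lambda$ points outward along $\del W$. A \emph{defining function} is a smooth $h:W\to(-\infty,0]$ with $h^{-1}(0)=\del W$ and $dh\neq0$ along $\del W$.

\begin{defn}
$\AC(W)$ is the space of pairs $(J,h)$, where $J$ is an almost complex structure and $h$ is a defining function. $\Liou(W)$ is the space of triples $(J,h,\lambda)$, where in addition $\lambda$ is a Liouville form, $d\lambda$ tames $J$, and $Zh>h$.
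\end{defn}

\begin{notation}\label{not:f}
A Liouville form determines a collar coordinate $r\in(0,1]$, with $Zr=r$ and $r=1$ on $\del W$. Fix a smooth convex function $f:[0,1]\to[-1,0]$ with $f=-1$ on $[0,\frac12]$ and $f(1)=0$. Then $f'\geq0$ and $f'(1)>0$. We extend $f(r)$ by $-1$ over the rest of $W$.
\end{notation}

\begin{remark}\label{rem:contractible}
The function $h=f(r)$ satisfies $Zh>h$, and the conditions on $h$ are convex. So $h$ is a contractible choice in both spaces. It is included only to make stabilization canonical. Likewise $J$ is a contractible choice once $\lambda$ is given.
\end{remark}

\begin{construction}[Stabilization]
Given a defining function $h$, put
\[
W^{(k)}=\{h+|y|^2\leq0\}\subset W\times\CC^k .
\]
If $h'$ is another defining function, then $h'/h$ is smooth and positive, and $(w,y)\mapsto(w,y\sqrt{h'/h})$ identifies the two manifolds. We use these identifications throughout. They make $W^{(k)}$ independent of $h$, and give a homomorphism $\Diff(W)\to\Diff(W^{(k)})$. The formula
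\[
(J,h,\lambda)\mapsto(J\oplus i,\ h+|y|^2,\ \lambda+\sigma)
\]
defines equivariant maps $\Liou(W)\to\Liou(W^{(k)})$ and $\AC(W)\to\AC(W^{(k)})$. These commute with forgetting $\lambda$, and with iteration. If $M$ is the completion of $(W,\lambda)$, the completion of $W^{(k)}$ is $M\times\CC^k$.
\end{construction}

\subsection{The classifying space}\label{sec:classifying}

\begin{defn}
A \emph{Liouville isomorphism} $(M,\theta)\to(M',\theta')$ is a diffeomorphism $\phi$ such that $\phi^*\theta'=\theta+dF$, with $F$ compactly supported. We let $\Aut^o(M)$ be the simplicial group of smooth families of Liouville automorphisms.
\end{defn}

\begin{warning}
In a family over a compact base we require the functions $F$ to be supported in a common compact set. The topology in~\cite[Section~2]{OT} is phrased differently. All our statements refer to the present convention.
\end{warning}

The next lemma is the usual Moser argument with parameters.

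\begin{lemma}\label{lem:moser}
Let $(M,\theta)$ be the completion of $(W,\lambda)$. The component of $\lambda$ in $\Liou(W)\hq\Diff(W)$ is weakly equivalent to $B\Aut^o(M)$.
\end{lemma}

\begin{proof}
By Remark~\ref{rem:contractible} we may forget $J$ and $h$. Let $E$ be the simplicial set of pairs consisting of a Liouville form $\lambda'$ on $W$ and a Liouville isomorphism from $M$ to the completion of $(W,\lambda')$. The groups $\Aut^o(M)$ and $\Diff(W)$ each act freely on $E$, and the actions commute.

The theorems of Gray and Moser trivialize the completions of a family of Liouville domains over a simplex; apply the argument of~\cite[Proposition~11.8]{CE} along the rays from a vertex. Hence $E/\Aut^o(M)$ is the union of those components of $\Liou(W)$ that meet the $\Diff(W)$-orbit of $\lambda$.

The quotient $E/\Diff(W)$ is the space of pairs $(F,D)$, where $F$ is a compactly supported function on $M$ and $D\subset M$ is a Liouville domain for $\theta+dF$ whose completion is $M$. This space is contractible. Given a compact family, flow $D$ outward until its interior contains the support of $F$, and then scale $F$ to zero. The domains for $\theta$ are bounded by graphs in the symplectization of $\del W$, so they form a convex set. The lemma follows by computing $E\hq(\Aut^o(M)\times\Diff(W))$ in two ways.
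\end{proof}

Stabilization therefore induces maps $B\Aut^o(M\times\CC^k)\to B\Aut^o(M\times\CC^{k+1})$. Their loops define $\Aut^{\st}(M)$. In the same way, $\Diff^U(W)$ is the loop space of $\AC(W)\hq\Diff(W)$, and forgetting $\lambda$ gives a map $\Aut^o(M)\to\Diff^U(W)$.

\subsection{Convexity}

\begin{lemma}\label{lem:outward}
Let $\Phi$ be a defining function on an almost complex manifold. At a boundary point where $dd^c\Phi$ tames $J$, the Liouville vector field $X$ of $d^c\Phi$ points outward.
\end{lemma}

\begin{proof}
We have $X\neq0$ because $d\Phi\neq0$. So $d\Phi(X)=d^c\Phi(JX)=dd^c\Phi(X,JX)>0$.
\end{proof}

Call $(J,h,\lambda)\in\Liou(W)$ \emph{adapted} if $J$ is compatible with $d\lambda$, if $d^cr=\lambda$ on $\{r\geq\frac12\}$, and if $h=f(r)$. For a given $\lambda$, the adapted triples form a non-empty contractible space. For an adapted triple we write $|v|^2=d\lambda(v,Jv)$, and we have
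\begin{equation}\label{eq:h}
d^ch=f'(r)\lambda,\qquad dd^ch(v,Jv)=f'(r)|v|^2+f''(r)\big(dr(v)^2+dr(Jv)^2\big)\geq0 .
\end{equation}
Along $\del W$ the inequality is strict for $v\neq0$.

\section{Imported results}

The proof of Theorem~\ref{thm:h} does not use this section. For a compact manifold $Y$, let $H(Y)$ be the space of smooth $h$-cobordisms on $Y$. Its loop space is the pseudo-isotopy space $C(Y)$. Multiplying an $h$-cobordism by an interval gives a map $H(Y)\to H(Y\times I)$, and $\cP(Y)=\hocolim_l\Omega H(Y\times I^l)$.

\begin{recollection}\label{rec}
We use the following facts.
\begin{enumerate}
\item\label{rec:igusa} The map $C(Y)\to\cP(Y)$ is $j$-connected if $\dim Y\geq\max(2j+7,3j+4)$~\cite{Ig}.
\item\label{rec:wjr} There is a natural equivalence $\cP(Y)\simeq\Omega^2\Wh(Y)$. Here $\Wh$ is a homotopy functor, and $A(Y)\simeq\Omega^\infty\Sigma^\infty Y_+\times\Wh(Y)$. For $c\geq3$, a $c$-connected map induces a $(c-2)$-connected map on $\cP$. See~\cite{WJR}.
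\item\label{rec:sc} If $Y$ is simply connected, then $\pi_0\cP(Y)=0$~\cite{Ce}, the groups $\pi_j\cP(Y)$ are finitely generated~\cite{Dw}, and their ranks are given by~\eqref{eq:rank}~\cite{Bu,Go}.
\item\label{rec:point} For $j=0,\dots,7$ the groups $\pi_{j+2}\Wh(*)$ are $0,\ \ZZ/2,\ 0,\ \ZZ,\ 0,\ \ZZ/2,\ 0,\ \ZZ\oplus\ZZ/2$~\cite{Ro,BM}. For $j\geq 0$ the rank is $1$ if $j\equiv3\bmod4$, and is $0$ otherwise.
\end{enumerate}
\end{recollection}

\section{Affine bundles over Liouville domains}\label{sec:affine}

\subsection{The almost complex structures}

Let $J$ be an almost complex structure on $W$, let $\lambda$ be any $1$-form, and let $k\geq0$. For $\CC^N$-valued functions $s$ and $1$-forms $\beta$ on $W$, put
\[
\nabla s=ds+ik\lambda s,\qquad \del_ks(v)=\tfrac12\big(\nabla s(v)-i\nabla s(Jv)\big),\qquad d_k\beta=d\beta+ik\lambda\wedge\beta .
\]
Call $\beta$ \emph{antilinear} if $\beta(Jv)=-i\beta(v)$.

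\begin{construction}
Let $\beta$ be antilinear, and let $\pi:W\times\CC^N\to W$ be the projection. Put $\eta=\nabla y+\beta$, where $\nabla y=dy+ik\lambda y$. We let $J_{k,\beta}$ be the unique almost complex structure on $W\times\CC^N$ for which $d\pi$ and $\eta$ are complex linear. Note that $J_{0,0}=J\oplus i$.
\end{construction}

Given a tangent vector $V$ of $W\times\CC^N$, we write $v=d\pi(V)$, and we abbreviate $J_{k,\beta}V$ to $JV$. Since $\pi$ is holomorphic, $d^c$ commutes with pullback from $W$.

\begin{lemma}\label{lem:levi}
With respect to $J_{k,\beta}$ we have
\begin{align}
d^c|y|^2&=\sigma+2k|y|^2\lambda+4\Im\langle y,\beta\rangle,\label{eq:dc}\\
dd^c|y|^2(V,JV)&=4|\eta(V)|^2+4|\beta(v)|^2+2k|y|^2\,d\lambda(v,Jv)+4\Im\langle y,d_k\beta(v,Jv)\rangle.\label{eq:levi}
\end{align}
\end{lemma}

\begin{proof}
We have $d|y|^2=2\Re\langle y,\nabla y\rangle=2\Re\langle y,\eta\rangle-2\Re\langle y,\beta\rangle$. Since $\eta$ is linear and $\beta$ is antilinear,
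\[
d^c|y|^2=2\Im\langle y,\eta\rangle+2\Im\langle y,\beta\rangle=2\Im\langle y,\nabla y\rangle+4\Im\langle y,\beta\rangle .
\]
This is~\eqref{eq:dc}. Next,
\[
d\langle y,\nabla y\rangle=\langle\nabla y\wedge\nabla y\rangle+ik|y|^2d\lambda,\qquad
d\langle y,\beta\rangle=\langle\nabla y\wedge\beta\rangle+\langle y,d_k\beta\rangle .
\]
Put $a=\eta(V)$ and $c=\beta(v)$. Then $\nabla y(V)=a-c$, $\nabla y(JV)=i(a+c)$ and $\beta(Jv)=-ic$. Therefore
\[
\langle\nabla y\wedge\nabla y\rangle(V,JV)=2i(|a|^2-|c|^2),\qquad
\langle\nabla y\wedge\beta\rangle(V,JV)=2i|c|^2 .
\]
Substituting gives~\eqref{eq:levi}.
\end{proof}

\begin{defn}
Suppose that $d\lambda$ is symplectic and compatible with $J$. An antilinear form $\beta$ is \emph{$k$-positive} if
\[
|d_k\beta(v,Jv)|<\sqrt{2k}\,|v|\,|\beta(v)|\qquad\text{for all }v\neq0 .
\]
\end{defn}

\begin{cor}\label{cor:psh}
Let $\beta$ be $k$-positive and let $\tau\geq0$. With respect to $J_{k,\tau\beta}$ we have $dd^c|y|^2(V,JV)\geq0$. The inequality is strict for $V\neq0$, unless both $\tau=0$ and $y=0$.
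\end{cor}

\begin{proof}
If $v=0$, then~\eqref{eq:levi} equals $4|\eta(V)|^2$. If $v\neq0$, put $A=2\tau|\beta(v)|$ and $B=\sqrt{2k}\,|y||v|$. The last three terms of~\eqref{eq:levi} sum to at least $A^2+B^2-2\kappa AB$, for some $\kappa<1$. This is positive unless $A=B=0$.
\end{proof}

\begin{remark}
Only the $(1,1)$-part of $d_k\beta$ enters~\eqref{eq:levi}. The form $\beta$ need not be close to $\bar\del$-closed, so the vanishing of $H^1$ for negative line bundles is no obstacle.
\end{remark}

\subsection{Existence of positive forms}

In this subsection $\dim W=2n$. We are given families $J_b$ and $\lambda_b$, for $b\in D^d$. For $b\in\del D^d$ we assume that $d\lambda_b$ is symplectic and compatible with $J_b$, and we write $g_b$ for the associated metric.

\begin{lemma}\label{lem:sections}
There is an integer $m$, depending only on $n$, with the following property. For all large $k$ there is a smooth family of nowhere zero maps $s_b:W\to\CC^{dm}$, $b\in\del D^d$, such that
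\begin{equation}\label{eq:s}
|\del_ks_b(v)|\leq\tfrac12\sqrt k\,|v|\,|s_b| .
\end{equation}
\end{lemma}

\begin{proof}
Choose an integer $R\geq4$ so large that $m=(10R)^{2n}$ satisfies $e\sqrt m\,e^{-R^2/16}<\frac12$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$, vanishes on $[1,\infty)$, and has $|\chi'|\leq4$. Extend the compatible pairs $(J_b,\lambda_b)$ over a slight enlargement of $W$. All error terms below are uniform in $p$, $b$ and $k$.

\emph{One section.} Let $p\in W$. For $x$ near $p$, let $\xi=\exp_p^{-1}(x)$, computed using $g_b$. Let $F_p(x)$ be the integral of $\lambda_b$ along the short geodesic from $p$ to $x$. Put
\[
s_p=\chi\big(\sqrt k\,|\xi|/R\big)\exp\big(-\tfrac k4|\xi|^2-ikF_p\big).
\]
For large $k$ this is a smooth function on $W$, and it depends smoothly on $b$. Write $g$ and $\omega$ for the values of $g_b$ and $d\lambda_b$ at $p$. The form $\lambda_b-dF_p$ is the radial primitive of $d\lambda_b$, so it equals $\frac12\omega(\xi,d\xi)+O(|\xi|^2)$. Hence, writing $G$ for the exponential factor in $s_p$,
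\[
\nabla G=-\tfrac k2\big(g(\xi,d\xi)-i\omega(\xi,d\xi)+O(|\xi|^2)\big)\,G .
\]
The form $g(\xi,\cdot)-i\omega(\xi,\cdot)$ is antilinear for $J_b(p)$, and $J_b$ differs from $J_b(p)$ by $O(|\xi|)$. So
\[
|\del_kG|=O\big(k|\xi|^2e^{-k|\xi|^2/4}\big)=O(1).
\]
The derivative of the cutoff has norm at most $\sqrt k$, and it is supported where $|G|\leq e^{-R^2/16}$. Thus
\begin{equation}\label{eq:sp}
|\del_ks_p|\leq\sqrt k\,e^{-R^2/16}+O(1).
\end{equation}
Moreover $|s_p|\geq e^{-1}$ wherever $|\xi|\leq2/\sqrt k$.

\emph{A small set of parameters.} Let $U\subset\del D^d$ be an open set on which lengths for $g_b$ are within a factor $2$ of lengths for one metric $g_U$. Let $P\subset W$ be a maximal $k^{-1/2}$-separated set for $g_U$. A volume comparison shows that, for large $k$, each $g_U$-ball of radius $4Rk^{-1/2}$ contains at most $m$ points of $P$. So we can color $P$ with $m$ colors in such a way that points of the same color are more than $4Rk^{-1/2}$ apart. For $b\in U$, the functions $s_p$ of one color then have disjoint supports.

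Summing the $s_p$ of each color gives a map $s^U_b:W\to\CC^m$. By maximality of $P$ we have $|s^U_b|\geq e^{-1}$ everywhere. By~\eqref{eq:sp},
\[
|\del_ks^U_b|\leq\sqrt m\,\big(\sqrt k\,e^{-R^2/16}+O(1)\big).
\]
The choice of $R$ now gives~\eqref{eq:s} for $s^U_b$, when $k$ is large.

\emph{All parameters.} Independently of $k$, cover $\del D^d$ by finitely many such sets $U$, divided into $d$ classes of pairwise disjoint sets. (Use the open stars of the barycenters in a fine triangulation.) Let $\rho_U$ be a subordinate partition of unity. For each class form the sum $\sum_U\rho_U(b)s^U_b$, in which at most one term is non-zero. These $d$ sums are the components of $s_b$. The inequality~\eqref{eq:s} is preserved by scalars and by direct sums.
\end{proof}

\begin{prop}\label{prop:beta}
Put $N(n,d)=(dm+1)(2n+d)$. There are $k>0$ and a smooth family of fiberwise injective antilinear forms
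\[
\beta_b:TW\to\CC^{N(n,d)},\qquad b\in D^d,
\]
such that $\beta_b$ is $k$-positive for $b\in\del D^d$.
\end{prop}

\begin{proof}
By general position there is a family of fiberwise injective antilinear forms $\alpha_b:TW\to\CC^{2n+d}$, for $b\in D^d$. By compactness there is a constant $C$ with
\[
|d\alpha_b(v,Jv)|\leq C|v||\alpha_b(v)|\qquad\text{for }b\in\del D^d.
\]
Choose $k$ so large that Lemma~\ref{lem:sections} applies and $\sqrt k+C<\sqrt{2k}$.

Extend $s_b$ to a nowhere zero family $W\to\CC^{dm+1}$ over $D^d$, by putting $s_{\rho b}=\big((1-\chi(\rho))s_b,\ \chi(\rho)\big)$ for $b\in\del D^d$ and $\rho\in[0,1]$. (If $d=0$, take $s=1$.) Put $\beta_b=s_b\otimes\alpha_b$. This form is antilinear and injective. Since $\alpha$ is antilinear,
\[
d_k\beta(v,Jv)=-2i\,\del_ks(v)\otimes\alpha(v)+s\otimes d\alpha(v,Jv).
\]
For $b\in\del D^d$, the right-hand side has norm at most $(\sqrt k+C)|v||\beta(v)|$.
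\end{proof}

\subsection{Proof of Theorem~\ref{thm:h}}

\begin{proof}[Proof of Theorem~\ref{thm:h}]
We are given $(J_b,h_b)$ for $b\in D^d$, and Liouville forms $\lambda_b$ for $b\in\del D^d$. After a homotopy of the square, we may assume that $(J_b,h_b,\lambda_b)$ is adapted for $b\in\del D^d$. Extend $\lambda_b$ to an arbitrary family of $1$-forms over $D^d$. Choose $N$, $k$ and $\beta_b$ by Proposition~\ref{prop:beta}. From now on we drop $b$ from the notation. Put
\[
\Phi_\epsilon=\epsilon h+|y|^2,\qquad D_\epsilon=\{\Phi_\epsilon\leq0\}\subset W\times\CC^N .
\]
Each $D_\epsilon$ is canonically identified with $W^{(N)}$.

We construct the homotopy in four stages. In each stage the domain and the almost complex structure are defined for all $b\in D^d$. For $b\in\del D^d$ we must check that the $1$-form $\Theta$ is Liouville, and that $d\Theta$ tames the almost complex structure. By Remark~\ref{rem:contractible}, defining functions can be supplied afterwards. The operator $d^c$ always refers to the almost complex structure in the same row. The constants $t_0,\epsilon_0>0$ are chosen below.
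\[
\begin{array}{c|c|c|c|c}
\text{stage}&\text{parameter}&\text{domain}&\text{structure}&\Theta\\ \hline
1&\tau:0\to1&D_1&J_{\tau k,0}&(1-\tau+\tau t_0)\lambda+d^c(\tau h+|y|^2)\\
2&\tau:0\to1&D_1&J_{k,\tau\beta}&t_0\lambda+d^c\Phi_1\\
3&t:t_0\to0&D_1&J_{k,\beta}&t\lambda+d^c\Phi_1\\
4&\epsilon:1\to\epsilon_0&D_\epsilon&J_{k,\beta}&d^c\Phi_\epsilon
\end{array}
\]
The first stage begins at $(J\oplus i,\lambda+\sigma)$, which is the stabilized square. Each later stage begins where the previous one ends.

\emph{Stage 1.} Any $t_0>0$ will do. By~\eqref{eq:h} and~\eqref{eq:levi},
\[
d\Theta(V,JV)\geq(1-\tau+\tau t_0)|v|^2+4|\eta(V)|^2,
\]
so $d\Theta$ tames $J_{\tau k,0}$. By~\eqref{eq:h} and~\eqref{eq:dc} we have $\Theta=u\lambda+\sigma$, where
\[
u=u_0+2\tau k|y|^2,\qquad u_0=1-\tau+\tau t_0+\tau f'(r).
\]
Note that $u_0>0$ and $Zu_0\geq0$. For $X=aZ+\frac12y\del_y$ we have $\lambda(X)=0$, and so
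\[
\iota_Xd\Theta=(Xu+au)\lambda+\sigma=\big(aZu_0+u-u_0+au\big)\lambda+\sigma .
\]
Hence the Liouville vector field of $\Theta$ is $X$, with $a=u_0/(u+Zu_0)>0$. We find
\[
X\Phi_1=a\,rf'(r)+|y|^2 .
\]
At a point of $\del D_1$, either $y\neq0$ or $r=1$. In both cases $X\Phi_1>0$.

\emph{Stages 2 and 3.} By~\eqref{eq:h} and Corollary~\ref{cor:psh}, $dd^c\Phi_1$ is non-negative on complex lines for all $\tau\in[0,1]$, and it tames $J_{k,\tau\beta}$ when $\tau>0$. It is always positive on complex lines in the fibers of $\pi$. Hence $d(t\lambda+d^c\Phi_1)$ tames $J_{k,\tau\beta}$ whenever $t>0$ or $\tau>0$. This covers both stages.

Along $\del D_1$, the form $dd^c\Phi_1$ tames $J_{k,\tau\beta}$ even when $\tau=0$. Indeed, where $y\neq0$ this is Corollary~\ref{cor:psh}. Where $y=0$ we are over $\del W$, and~\eqref{eq:h} is strict. By Lemma~\ref{lem:outward}, the Liouville vector field of $d^c\Phi_1$ points outward along $\del D_1$, for all $\tau\in[0,1]$ and $b\in\del D^d$. By compactness there is $t_0>0$ such that the same holds for $t\lambda+d^c\Phi_1$, for all $t\in[0,t_0]$. We use this $t_0$.

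\emph{Stage 4.} For $b\in\del D^d$ and every $\epsilon>0$, the form $dd^c\Phi_\epsilon$ tames $J_{k,\beta}$, by~\eqref{eq:h} and Corollary~\ref{cor:psh}. So $d^c\Phi_\epsilon$ is a Liouville form on $D_\epsilon$, by Lemma~\ref{lem:outward}.

\emph{The diagonal.} Now let $b\in D^d$ be arbitrary. Along $y=0$, formula~\eqref{eq:levi} reads
\[
dd^c|y|^2(V,JV)=4|\eta(V)|^2+4|\beta(v)|^2 .
\]
This is positive for $V\neq0$, because $\beta$ is injective. By compactness, $dd^c|y|^2$ tames $J_{k,\beta}$ on $\{|y|\leq\delta\}$, for some $\delta>0$ independent of $b$. Choose $\epsilon_0\in(0,1]$ so small that, for all $b\in D^d$, the domain $D_{\epsilon_0}$ lies in this region and $dd^c\Phi_{\epsilon_0}$ tames $J_{k,\beta}$ there. Then $d^c\Phi_{\epsilon_0}$ is a Liouville form on $D_{\epsilon_0}$ for every $b\in D^d$. This is the required diagonal.

Finally, apply what we have proved to each of the manifolds $W^{(l)}$. Every square for the map of homotopy colimits comes, up to homotopy, from a finite stage, so it admits a diagonal up to homotopy. Hence that map is a weak equivalence.
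\end{proof}

\begin{remark}
The final structures are given by strictly plurisubharmonic functions, which can be perturbed to be Morse. So the proof also shows that each Liouville domain is stably deformation equivalent to a Weinstein domain.
\end{remark}

\section{The smooth calculation}\label{sec:smooth}

\subsection{Diffeomorphisms of thickenings}

The following is a standard application of pseudo-isotopy theory. We include the argument in order to keep track of almost complex structures and of stabilization.

\begin{prop}\label{prop:smooth}
Let $(W,J)$ be a compact connected almost complex manifold with non-empty boundary. There is a homotopy fiber sequence
\[
\cP(W)\to\hocolim_k\Diff^U(W^{(k)})\to\hAut^s(W,TW),
\]
in which the second map is surjective on components.
\end{prop}

\begin{proof}
Put $X=W^{(k)}$, with $k\geq2$. Let $\Emb^U(X)$ be the space of pairs $(e,\gamma)$, where $e:X\to X$ is an embedding and a homotopy equivalence, and $\gamma$ is a path from $e^*J$ to $J$. The path $\gamma$ deforms $de$ to a complex linear map. So we have maps
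\[
\Diff^U(X)\to\Emb^U(X)\to\hAut(W,TW),
\]
whose composite is compatible with stabilization.

\emph{The second map.} We claim that its connectivity tends to infinity with $k$. The manifold $X$ shrinks into any neighborhood of $W\times0$, which has codimension $2k$. By general position, the inclusion of embeddings $X\to X$ into immersions is therefore as highly connected as we wish, when $k$ is large. By the Smale--Hirsch theorem, the space of immersions with a path $\gamma$ is equivalent to the space of complex bundle maps $TX\to TX$ that are isomorphisms on fibers. The rank of $TX$ grows with $k$, while $X\simeq W$. So this space approximates the space of stable bundle maps, which proves the claim.

\emph{The first map.} Let $X_0\subset X$ be the complement of an open collar. By isotopy extension, restriction
\[
\Diff(X)\to\Emb(X_0,\operatorname{int}X)
\]
is a fibration. Its fiber over the inclusion is $C(\del X)$, and its image consists of the embeddings whose complement is a product. The paths $\gamma$ depend only on the embedding, so the first map has the same homotopy fiber.

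Since $k\geq2$, we have $\dim X\geq6$, and $X$ has a spine of codimension at least four. The complement of an embedding $e$ that is a homotopy equivalence is then an $h$-cobordism, whose torsion is that of $e$. By the $s$-cobordism theorem, the first map hits exactly the components on which $e$ is simple.

\emph{The fibers.} The inclusion of the fiber is the loop of the map that sends an $h$-cobordism $V$ on $\del X$ to the manifold $X\cup V$. Up to rounding corners,
\[
(X\cup V)\times D^2=(X\times D^2)\cup(V\times D^2).
\]
So on fibers, stabilization is the loop of the composite
\[
H(\del W^{(k)})\to H(\del W^{(k)}\times D^2)\to H(\del W^{(k+1)}),
\]
where the first map multiplies by $D^2$ and the second extends by a product cobordism. The maps
\[
C(\del W^{(k)})\to\cP(\del W^{(k)})\to\cP(W)
\]
are therefore compatible as $k$ varies. The projection $\del W^{(k)}\to W$ is $(2k-1)$-connected. By Recollection~\ref{rec}(\ref{rec:igusa}) and~(\ref{rec:wjr}), the connectivity of both maps tends to infinity with $k$. Passing to the colimit gives the proposition.
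\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M$ be the completion of $W$. The map
\[
\Liou(W^{(k)})\hq\Diff(W^{(k)})\to\AC(W^{(k)})\hq\Diff(W^{(k)})
\]
is a map of fibrations over $B\Diff(W^{(k)})$, compatible with stabilization. By Theorem~\ref{thm:h}, it becomes a weak equivalence on fibers in the colimit. Hence it becomes a weak equivalence on total spaces. Taking loops and applying Lemma~\ref{lem:moser}, we obtain
\begin{equation}\label{eq:equiv}
\Aut^{\st}(M)\simeq\hocolim_k\Diff^U(W^{(k)}).
\end{equation}
Now apply Proposition~\ref{prop:smooth}.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Write $G_d$ for the $d$th relative homotopy group (or set) of the map $\Liou(W)\to\AC(W)$, based at $\lambda$. By Lemma~\ref{lem:moser} there is an exact sequence
\[
G_{j+2}\to\pi_j\Aut^o(M)\to\pi_j\Diff^U(W)\to G_{j+1},
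\]
natural under stabilization. The function $N(n,d)$ increases with $d$. So by Theorem~\ref{thm:h}, stabilizing $N$ times is trivial on both $G_{j+2}$ and $G_{j+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
For $M=\CC^n$ we have $\hAut^s(M,TM)\simeq U$. The linear actions of the groups $U(n+k)$ give a section of the second map in Theorem~\ref{thm:main}. Since $\Aut^{\st}(M)$ is a loop space, multiplying this section with the inclusion of the fiber gives a weak equivalence from $U\times\cP(*)$. Now use Bott periodicity and Recollection~\ref{rec}(\ref{rec:wjr}) and~(\ref{rec:point}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sc}]
All homotopy equivalences of $M$ are simple, and $\pi_0\cP(M)=0$. This gives the first claim. The higher homotopy groups of $\hAut(M,TM)$ are finitely generated by obstruction theory, and those of $\cP(M)$ by Recollection~\ref{rec}(\ref{rec:sc}). So $\pi_j\Aut^{\st}(M)$ is a finitely generated abelian group for $j\geq1$. Its identity map therefore factors through $\pi_j\Aut^o(M\times\CC^k)$ for some $k$, and hence for all larger $k$.
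\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cotangent}]
Put $M=T^*Q$. By Theorem~\ref{thm:main}, it suffices to show that
\[
\pi_{j+1}\Aut^{\st}(M)\to\pi_{j+1}\hAut(M,TM)
\]
is onto, or rationally onto. The fiber of $\hAut(M,TM)\to\hAut(Q)$ is $\Map(Q,U)$. A family of maps $A:W\to U(k)$ gives a family of diffeomorphisms $(w,y)\mapsto(w,A(w)y)$ of $W^{(k)}$. Their derivatives are block triangular with complex linear diagonal blocks, so they define a family in $\Diff^U(W^{(k)})$. By~\eqref{eq:equiv}, the image therefore contains every class coming from $\Map(Q,U)$. By hypothesis, cotangent lifts of diffeomorphisms account for the image in $\pi_{j+1}\hAut(Q)$.
\end{proof}

\end{document}
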